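\documentclass[a4paper,12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,mathptmx}
\usepackage[margin=3.2cm]{geometry}
\usepackage[colorlinks]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{thmA}{Theorem}
\renewcommand{\thethmA}{\Alph{thmA}}
\newtheorem*{problem*}{Problem}
\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem*{ex*}{Example}

\DeclareMathOperator{\MacP}{MacP}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\sign}{sign}
\DeclareMathOperator{\ph}{ph}
\DeclareMathOperator{\St}{St}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\bbS}{\mathbb S}
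\newcommand{\bbP}{\mathbb P}
\newcommand{\bP}{\mathbf P}
\newcommand{\cV}{\mathcal V}
\newcommand{\cF}{\mathcal F}
\newcommand{\cR}{\mathcal R}
\newcommand{\cK}{\mathcal K}
\newcommand{\tmu}{\widetilde\mu}

\title{Phased flags and characteristic classes of matroid bundles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove MacPherson's conjecture that every characteristic class of a real vector bundle is carried by its matroid bundle. It holds in integral cohomology and in every generalized cohomology theory. More precisely, we attach integral Pontryagin classes and a stable real vector bundle to every matroid bundle, and we show that the stabilization map $BO(k)\to BO$ factors through the MacPhersonian. The construction, which is related to flag matroids over the phase hyperfield, provides a complex projective space for every oriented matroid, realizable or not.
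\end{abstract}

\maketitle

{\small\tableofcontents}

\section*{Introduction}

Oriented matroids entered the theory of characteristic classes with the formula of Gelfand and MacPherson \cite{GM92} for the rational Pontryagin classes of a triangulated smooth manifold. In \cite{Mac93}, MacPherson turned the ingredients of this formula into a bundle theory, in which oriented matroids replace vector spaces. Every real vector bundle has an associated \emph{matroid bundle}, and MacPherson conjectured that no characteristic class is lost in this passage; see the introduction of \cite{AD02}.

Anderson and Davis proved the conjecture in \cite{AD02} for cohomology modulo $2$ and for the Euler class. The classifying spaces of the two theories agree in rank at most $2$ (see \cite{Bab94,MZ93}); for rank $3$ we refer to the work of Dobbins \cite{Dob21}. Biss claimed in \cite{Bis03} that they agree in every rank, which would imply the conjecture, but this claim was withdrawn after Mn\"ev pointed out an error in \cite{Mne07}. As far as we know, the existence of integral Pontryagin classes for matroid bundles of arbitrary rank has remained open.

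The classes of Anderson and Davis come from a spherical fibration. Integral Pontryagin classes cannot be found in this way: by a result of Milnor \cite[\S9]{Mil64}, they are not even invariants of the topological bundle underlying a vector bundle. Some part of the linear structure has to be recovered from the oriented matroid.

\subsection*{Summary of results}
We recover the projective space of the complexification. We use a notion of complex line in an oriented matroid, which can be expressed in the theory of flag matroids with coefficients of Jarra and Lorscheid \cite{JL24}. We show that a suitable neighbourhood of the set of these lines has the homotopy type of a complex projective space, and that these neighbourhoods fit together over any matroid bundle. Grothendieck's construction of Chern classes, carried out in integral cohomology and in $KR$-theory, then proves MacPherson's conjecture.

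\subsection*{Matroid bundles}
The \emph{MacPhersonian} $\MacP(k,E)$ is the set of oriented matroids of rank $k$ on $E$, ordered by weak maps. For $E=\N$ we allow only finitely many non-loops and write $\MacP(k,\infty)$. A \emph{matroid bundle of rank $k$} over a countable poset $Q$ is an order preserving map $\xi:Q\to\MacP(k,E)$. The identity of $\MacP(k,\infty)$ is the \emph{universal} matroid bundle. Sending a linear subspace to its oriented matroid leads to a map
\[
 \tmu:\ BO(k)=\Gr(k,\R^\infty)\ \longrightarrow\ |\MacP(k,\infty)|
\]
to the order complex, and the conjecture asserts that $\tmu^*$ is surjective in cohomology. Throughout the text, $k\geq1$.

\subsection*{Phased flags}
An oriented matroid $M$ is a matroid over the sign hyperfield $\bbS$, and it has a push-forward $M_\bbP$ to the phase hyperfield $\bbP$. The phases of a non-zero vector $z\in\C^E$ form a $\bbP$-matroid of rank $1$. By the cryptomorphism of \cite{JL24}, this matroid and $M_\bbP$ form a flag precisely if the signs of $\Re(\lambda z)$ are a covector of $M$ for all $\lambda\in\C$. The set of these $z$ is neither open nor monotone in $M$, and we enlarge it to
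\[
 U(M)=\big\{z\in\C^E \,\big|\, \sign\Re(\lambda z)\geq C\text{ for some $\lambda\in\C$ and some cocircuit $C$}\big\}.
\]
We call $\Pi(M)=U(M)/\C^\times$ the \emph{complex projective space of $M$}. The following result, which combines Lemma~\ref{lem:U} and Theorem~\ref{thm:projective}, is the combinatorial core of the paper.

\begin{thmA}\label{thmA}
Let $M$ be an oriented matroid and $B$ a basis of $M$. The coordinate projection $\Pi(M)\to\bP(\C^B)$ is a weak homotopy equivalence, and so is its restriction to the fixed points of complex conjugation. If $M\geq M'$ is a weak map of oriented matroids of equal rank, then $\Pi(M)\subset\Pi(M')$.
\end{thmA}

\begin{ex*}
Let $M$ be the oriented matroid of the plane $x_1+x_2+x_3=0$ in $\R^3$. The complement of $\Pi(M)$ in $\bP(\C^3)$ is the closed triangle of points with non-negative real coordinates. Thus $\Pi(M)$ is homotopy equivalent to a projective line.
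\end{ex*}

\subsection*{Pontryagin classes and stable vector bundles}
Let $\gamma$ be the tautological bundle on $BO(k)$. The next result is contained in Theorem~\ref{thm:classes} and Corollary~\ref{cor:kappa}.

\begin{thmA}\label{thmB}
Every matroid bundle $\xi$ of rank $k$ over $Q$ has natural classes
\[
 p_i(\xi)\in H^{4i}(|Q|;\Z)\qquad\text{and}\qquad[\xi]\in KO(|Q|)
\]
with the following properties.
\begin{enumerate}
 \item The class $[\xi]$ has rank $k$, and $p_i(\xi)=0$ for $2i>k$.
 \item We have $[\xi\oplus\eta]=[\xi]+[\eta]$, and the total Pontryagin classes satisfy $p(\xi\oplus\eta)=p(\xi)p(\eta)$ modulo $2$-torsion.
 \item If $\xi$ is universal, then $\tmu^*p_i(\xi)=p_i(\gamma)$ and $\tmu^*[\xi]=[\gamma]$.
\end{enumerate}
In particular, there is a map $\kappa:|\MacP(k,\infty)|\to BO$ such that $\kappa\circ\tmu$ is homotopic to the stabilization map $BO(k)\to BO$.
\end{thmA}

This yields MacPherson's conjecture in a strong form (Theorem~\ref{thm:conjecture}).

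\begin{thmA}\label{thmC}
The map $\tmu$ has a left inverse in the stable homotopy category. Consequently,
\[
 \tmu^*:\ h^*\big(|\MacP(k,\infty)|\big)\ \longrightarrow\ h^*\big(BO(k)\big)
\]
is split surjective for every generalized cohomology theory $h$, and in particular for integral cohomology.
\end{thmA}

\begin{ex*}
Milnor exhibits in \cite[\S9]{Mil64} a vector bundle that is stably trivial as a topological microbundle and has a non-zero integral Pontryagin class. By Theorem~\ref{thmB}, its matroid bundle is non-trivial. So matroid bundles retain information that topological bundles lose.
\end{ex*}

\subsection*{Application to classification and homotopy groups}
Two matroid bundles are isomorphic precisely if their classifying maps to $|\MacP(k,\infty)|$ are homotopic; see \cite[\S2.1]{AD02}. For an oriented matroid $M$ on $E$, let $\Gamma(k,M)\subset\MacP(k,E)$ be the poset of its quotients of rank $k$. A subspace $W\subset\R^E$ that realizes $M$ yields a map $\tmu:\Gr(k,W)\to|\Gamma(k,M)|$, in whose image we choose a base point.

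\begin{thmA}\label{thmD}
\begin{enumerate}
 \item Let $V$ and $V'$ be real vector bundles of rank $k$ on a CW complex of finite dimension $d$ whose matroid bundles are isomorphic. Then $V$ and $V'$ are stably isomorphic, and they are isomorphic if $d<k$.
 \item Let $M$ be realized by $W$ and $m=\min\{k,\dim W-k\}$. Then $\pi_i(BO)$ is a quotient of $\pi_i|\Gamma(k,M)|$ for $1\leq i\leq m$, and $\tmu$ is split injective on $\pi_i$ for $1\leq i<m$.
\end{enumerate}
\end{thmA}

\begin{proof}
For (1), compose the two classifying maps with $\kappa$ and use that $BO(k)\to BO$ is $k$-connected. For (2), the inclusion $\Gamma(k,M)\subset\MacP(k,E)$ is a matroid bundle $\xi$. By Proposition~\ref{prop:comparison}, the composite of $\tmu$ with the map $|\Gamma(k,M)|\to BO$ given by $[\xi]-k$ classifies the tautological bundle on $\Gr(k,W)$. This composite is $m$-connected, which implies both claims.
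\end{proof}

In particular, $\pi_{4j}|\Gamma(k,M)|$ has a direct summand $\Z$ for $4\leq 4j\leq m$. In the same range, \cite[Thm.~D]{AD02} provides a finite cyclic subquotient, which is detected by the $J$-homomorphism.

We do not decide whether $\tmu:BO(k)\to|\MacP(k,\infty)|$ is a homotopy equivalence. A natural next step is the following.

\begin{problem*}
Does $\kappa$ lift to a map $|\MacP(k,\infty)|\to BO(k)$ that is left inverse to $\tmu$?
\end{problem*}

\subsection*{Relation to rank two quotients and complexified arrangements}
The real and imaginary parts of a phased flag span a quotient of $M$ of rank at most $2$. The use of such quotients for Pontryagin classes goes back to \cite{GM92}, where the formula depends on a ``fixing cycle'' that is supplied by a smooth structure. For a single oriented matroid, Babson \cite{Bab94} studies the topology of rank $2$ quotients and Bj\"orner \cite{Bjo92} that of the closely related cellular strings. Bj\"orner and Ziegler \cite{BZ92} model the sphere of the complexification by pairs of covectors, and Delucchi and Falk \cite{DF17} model the complexified complement together with an action of $\Z/4$. Matroids over $\bbP$ originate in \cite{ADe12}.

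The feature of $U(M)$ that we add is that it carries an action of all of $\C^\times$ and of conjugation while being monotone under weak maps. Its real points are a version of the covector sphere of \cite{AD02}, and the passage to the largest covector below a sign vector is used by Anderson in \cite{And01}.

\section{Oriented matroids and posets}

This section fixes notation and collects the facts that we use. Our reference for oriented matroids is \cite{BLSWZ}.

\subsection{Covectors}
We order $\bbS=\{0,+,-\}$ by $0<+$ and $0<-$, and we order sign vectors entrywise. The composition $X\circ Y$ agrees with $X$ where $X$ is non-zero and with $Y$ elsewhere.

The set $\cV^*(M)\subset\bbS^E$ of covectors of an oriented matroid $M$ consists of the sign vectors that are orthogonal to all circuits. It is closed under negation and composition, and its minimal non-zero elements are the cocircuits. If $B$ is a basis, then the restriction $\cV^*(M)\to\bbS^B$ is surjective and sends only $0$ to $0$. For $Y\in\bbS^E$, the composition of all covectors $X\leq Y$ is the largest covector below $Y$. We denote it by $\lfloor Y\rfloor$.

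If $E$ is countably infinite, then oriented matroids on $E$ have finitely many non-loops, and $\R^E$ and $\C^E$ denote the spaces of finitely supported vectors with the weak topology.

\subsection{Weak maps}
We write $M\geq M'$ if every covector of $M'$ lies below a covector of $M$. For oriented matroids of equal rank, this relation passes to the duals, and the description of weak maps by circuits gives the following fact; see \cite[\S7.7]{BLSWZ}.
\begin{equation}\label{eq:weak}
 \text{If $M\geq M'$, then every cocircuit of $M$ lies above a cocircuit of $M'$.}
\end{equation}

\subsection{The comparison map}
For a chain $\sigma$ in a poset $Q$, let $\St(\sigma)\subset|Q|$ be the open star of the simplex $\sigma$, which is contractible.

A finite dimensional subspace $V\subset\R^E$ defines the oriented matroid $\mu(V)$ whose covectors are the sign vectors of the elements of $V$. Let $E$ be finite, $W\subset\R^E$ a subspace and $M=\mu(W)$. By \cite[\S2.2]{AD02}, there is a triangulation of $\Gr(k,W)$ such that $\mu$ is constant on open simplices. The map $\tmu:\Gr(k,W)\to|\Gamma(k,M)|$ is simplicial on the barycentric subdivision and agrees with $\mu$ on its vertices. For $W=\R^E$ and growing $E$, these maps can be chosen compatibly, which defines $\tmu$ on $BO(k)$. We only need the following consequence of the construction.
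\begin{equation}\label{eq:mu}
 \text{For every $V$, there is an $N\leq\mu(V)$ with $\tmu(V)\in\St(N)$.}
\end{equation}

\subsection{Fibre lemmas}
We consider a finite poset $Q$ as a topological space whose open sets are the upper sets. This space is weakly equivalent to $|Q|$. From here on, \emph{equivalence} means weak homotopy equivalence and \emph{contractible} means weakly contractible; in particular, contractible spaces are non-empty.

Two continuous maps $f\leq g$ into $Q$ are homotopic. We also use the theorems of McCord \cite[Thm.~6]{McC66} and Quillen \cite[Prop.~1.6]{Qui78} in the following form.

\begin{lemma}\label{lem:fibre}
A continuous map $f:A\to Q$ to a finite poset is an equivalence if $f^{-1}(Q_{\geq q})$ is contractible for all $q\in Q$. If $A$ is a finite poset, then the same holds with $Q_{\leq q}$ in place of $Q_{\geq q}$.
\end{lemma}

\subsection{Convex sets of covectors}
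The next fact is well known. We include a short proof.

\begin{lemma}\label{lem:convex}
Let $M$ be an oriented matroid on a finite set $E$, let $S\subset E$ and $Y\in\bbS^S$. Then $\cK=\{X\in\cV^*(M)\mid X|_S=Y\}$ is empty or contractible.
\end{lemma}

\begin{proof}
Assume that $\cK\neq\emptyset$. If $Y=0$, then $0$ is the minimum of $\cK$. Otherwise we contract the zero set of $Y$, reorient and delete loops. This reduces to the case that $S\neq\emptyset$ and that $Y$ is positive on $S$.

Represent $M$ by an essential arrangement of pseudospheres (\cite[Ch.~5]{BLSWZ}), and let $A$ be the intersection of the open positive sides of the elements of $S$. Sending a point to its sign vector defines a map $A\to\cK$. The preimage of $\cK_{\geq X}$ is the open star of a cell in a regular cell complex, so the map is an equivalence by Lemma~\ref{lem:fibre}.

Choose a minimal set $D$ such that $S\cup D$ spans $M$. The subarrangement indexed by $S\cup D$ is essential, and the elements of $D$ are coloops of the restriction of $M$ to $S\cup D$. In the cell complex of this subarrangement, $A$ is the open star of the cell with sign vector $(Y,0)$. Hence $A$ is contractible.
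\end{proof}

\section{The complex projective space of an oriented matroid}

Let $M$ be an oriented matroid of rank $k$ on $E$. For $\theta\in\R$, $w\in\C$ and $z\in\C^E$, we put
\[
 \ell_\theta(w)=\Re(e^{-i\theta}w)\qquad\text{and}\qquad s_\theta(z)=\big(\sign\ell_\theta(z_e)\big)_{e\in E}\ \in\ \bbS^E .
\]

\subsection{Phased flags}
The phase hyperfield $\bbP$ consists of $0$ and the complex numbers of modulus $1$. A formal sum of units is null if some linear combination of its terms with strictly positive coefficients vanishes; see \cite{BB19}. We use the trivial involution on $\bbP$ and write $\ph:\C\to\bbP$ for the phase map. Let $M_\bbP$ be the push-forward of $M$ along $\bbS\subset\bbP$.

By \cite[Thm.~B]{JL24}, two matroids $N$ and $N'$ over a tract form a flag $(N,N')$ if and only if every cocircuit of $N$ is orthogonal to every circuit of $N'$.

\begin{prop}\label{prop:flags}
Let $z\in\C^E$ be non-zero and $[\ph z]$ the $\bbP$-matroid of rank $1$ with Grassmann--Pl\"ucker function $e\mapsto\ph(z_e)$. The following are equivalent:
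\begin{enumerate}
 \item $([\ph z],M_\bbP)$ is a flag $\bbP$-matroid;
 \item $s_\theta(z)\in\cV^*(M)$ for all $\theta\in\R$.
\end{enumerate}
Both hold if $M=\mu(V)$ and $z\in V\otimes\C$.
\end{prop}

\begin{proof}
Up to scalars, $\ph z$ is the only cocircuit of $[\ph z]$, and the circuits of $M_\bbP$ are those of $M$. So (1) says that for every circuit $C$ of $M$, some strictly positive combination of the numbers $C(e)z_e$ vanishes. By Stiemke's theorem of the alternative, this happens precisely if for every $\theta$ the real numbers $C(e)\ell_\theta(z_e)$ all vanish or take both signs. This is the orthogonality of $s_\theta(z)$ and $C$, which shows that (1) and (2) are equivalent. The last claim holds since $\Re(e^{-i\theta}z)\in V$.
\end{proof}

\subsection{Definition}
We enlarge the set of phased flags as follows.

\begin{df}
Let $U(M)$ be the set of all $z\in\C^E$ such that $\lfloor s_\theta(z)\rfloor\neq0$ for some $\theta\in\R$.
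\end{df}

\begin{lemma}\label{lem:U}
The set $U(M)$ is open in $\C^E\setminus0$ and invariant under $\C^\times$ and conjugation. It contains every $z$ that satisfies the conditions of Proposition~\ref{prop:flags}. If $M'$ has rank $k$ and $M\geq M'$, then $U(M)\subset U(M')$.
\end{lemma}

\begin{proof}
For a cocircuit $C$, the condition $s_\theta(z)\geq C$ consists of finitely many strict inequalities. Invariance follows from $s_\theta(e^{i\varphi}z)=s_{\theta-\varphi}(z)$ and $s_\theta(\overline z)=s_{-\theta}(z)$. If $z\neq0$, then some $s_\theta(z)$ is non-zero, which gives the second claim. The last claim follows from \eqref{eq:weak}.
\end{proof}

Thus $\Pi(M)=U(M)/\C^\times$ is an open subset of $\bP(\C^E)$ that is stable under conjugation. Since every cocircuit meets every basis $B$, the coordinate projection maps $U(M)$ to $\C^B\setminus0$.

A loop of $M$ contributes a factor $\C$ to $U(M)$. For the study of the homotopy type we may therefore assume that $E$ is finite, and we do so in the rest of this section.

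\subsection{Finite sets of angles}
Let $\Theta=\{\theta_1<\dots<\theta_m\}$ be a non-empty finite subset of $[0,\pi)$. Define
\[
 U_\Theta=\big\{z\in\C^E\,\big|\,\lfloor s_\theta(z)\rfloor\neq0\text{ for some }\theta\in\Theta\big\}.
\]
Since $s_{\theta+\pi}=-s_\theta$, the set $U(M)$ is the directed union of the open sets $U_\Theta$.

For a tuple $X=(X_1,\dots,X_m)$ of covectors, consider the open convex cone
\[
 O(X)=\big\{z\in\C^E\,\big|\,s_{\theta_j}(z)\geq X_j\text{ for }j=1,\dots,m\big\}.
\]
We work with two subposets $\cF_\Theta\subset\cR_\Theta$ of $\cV^*(M)^m$:
\begin{align*}
 \cF_\Theta&=\big\{X\,\big|\,X=(s_{\theta_1}(z),\dots,s_{\theta_m}(z))\text{ for some }z\in\C^E\big\},\\
 \cR_\Theta&=\big\{X\,\big|\,O(X)\neq\emptyset\big\}.
\end{align*}
The poset $\cF_\Theta$ records the flag condition of Proposition~\ref{prop:flags} at the angles in $\Theta$. The poset $\cR_\Theta$ is a model for $U_\Theta$.

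\begin{lemma}\label{lem:rho}
The map $\rho_\Theta:U_\Theta\to\cR_\Theta\setminus0$ that sends $z$ to $(\lfloor s_{\theta_j}(z)\rfloor)_{j=1,\dots,m}$ is an equivalence.
\end{lemma}

\begin{proof}
The preimage of the upper set of $X\neq0$ is $O(X)$, which is open, convex and non-empty. Apply Lemma~\ref{lem:fibre}.
\end{proof}

Both posets can be described one element at a time. Assume that $m\geq2$, and call $y\in\bbS^m$ \emph{admissible} if $y=(\sign\ell_{\theta_j}(w))_j$ for some $w\in\C$. For $w\neq0$, the function $\theta\mapsto\ell_\theta(w)$ has exactly one zero in $[0,\pi)$ and changes its sign there. Hence the admissible vectors are $0$ and the vectors
\begin{equation}\label{eq:admissible}
 (a,\dots,a,-a,\dots,-a)\qquad\text{and}\qquad(a,\dots,a,0,-a,\dots,-a),
\end{equation}
where $a\in\{+,-\}$ and either run may be empty. Write $X(e)=(X_1(e),\dots,X_m(e))$. A tuple $X$ of covectors is in $\cF_\Theta$ if and only if every $X(e)$ is admissible, and it is in $\cR_\Theta$ if and only if every $X(e)$ lies below an admissible vector.

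\subsection{Completing partial flags}
We keep $m\geq2$. For $X\in\cR_\Theta$ and $0\leq j\leq m$, let
\[
 \cF_j(X)=\big\{Y\in\cV^*(M)^j\,\big|\,\text{there is a }z\in O(X)\text{ with }s_{\theta_i}(z)=Y_i\text{ for all }i\leq j\big\}.
\]
Then $\cF_0(X)$ is a point and $\cF_m(X)=\{Y\in\cF_\Theta\mid Y\geq X\}$. We pass from one to the other by adding one covector at a time.

\begin{lemma}\label{lem:step}
Let $X\in\cR_\Theta$, $1\leq j\leq m$ and $Y\in\cF_{j-1}(X)$. Then the poset
\[
 \cK(X,Y)=\{Z\in\cV^*(M)\mid(Y,Z)\in\cF_j(X)\}
\]
is contractible.
\end{lemma}

\begin{proof}
The set of all $z\in O(X)$ with $s_{\theta_i}(z)=Y_i$ for $i<j$ is a product of non-empty, relatively open convex cones $K_e\subset\C$, one for each $e\in E$. A covector $Z$ lies in $\cK(X,Y)$ if and only if $Z(e)\in\sign\ell_{\theta_j}(K_e)$ for all $e$. The image $\ell_{\theta_j}(K_e)$ is $\{0\}$, an open half-line or $\R$. So $\cK(X,Y)$ is defined by prescribing some entries of $Z$. By Lemma~\ref{lem:convex}, it suffices to find one element of $\cK(X,Y)$. We claim that the covector
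\[
 Z=\begin{cases}
 X_1\circ X_2\circ\dots\circ X_m&\text{if }j=1,\\
 X_j\circ Y_{j-1}\circ X_{j+1}\circ\dots\circ X_m\circ(-Y_1)&\text{if }j\geq2
 \end{cases}
\]
is such an element.

Fix $e\in E$. By assumption, there is an admissible $y\geq X(e)$ with $y_i=Y_i(e)$ for $i<j$. We have to find such a $y$ that also satisfies $y_j=Z(e)$. If $X_j(e)\neq0$, then $y_j=X_j(e)=Z(e)$ and we are done. So let $X_j(e)=0$.

\medskip\noindent\textbf{Case 1:} $j=1$. If $X(e)=0$, then we replace $y$ by $0$. Otherwise let $X_i(e)=a$ be the first non-zero entry of $X(e)$, so that $Z(e)=a=y_i$. By \eqref{eq:admissible}, either $y_1=\dots=y_i=a$ or $y_i=\dots=y_m=a$. In the former case $y$ has the desired property, and in the latter case we replace $y$ by $(a,\dots,a)$.

\medskip\noindent\textbf{Case 2:} $j\geq2$ and $y_{j-1}=a\neq0$. Then $Z(e)=a$. If $y_j\neq a$, then \eqref{eq:admissible} shows that $y_i=a$ for $i<j$ and $y_i=-a$ for $i>j$. Changing $y_j$ to $a$ leaves $y$ admissible. It preserves $y\geq X(e)$ because $X_j(e)=0$.

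\medskip\noindent\textbf{Case 3:} $j\geq2$ and $y_{j-1}=0$. There is a $b\in\bbS$ such that $y_i=b$ for $i\geq j$ and $y_i=-b$ for $i<j-1$. Thus each of $X_{j+1}(e),\dots,X_m(e)$ and $-Y_1(e)$ is $0$ or $b$. If one of them is non-zero, then $Z(e)=b=y_j$. Otherwise $Z(e)=0$. For $j>2$ we then have $b=-Y_1(e)=0$, so $y_j=Z(e)$. For $j=2$ we have $Y_1(e)=0$ and $X(e)=0$, and we replace $y$ by $0$.
\end{proof}

\begin{prop}\label{prop:complete}
For every $X\in\cR_\Theta$, the poset $\{Y\in\cF_\Theta\mid Y\geq X\}$ is contractible.
\end{prop}

\begin{proof}
It suffices to show that the map $f:\cF_j(X)\to\cF_{j-1}(X)$ that forgets the last covector is an equivalence for $j=1,\dots,m$. We apply Lemma~\ref{lem:fibre} twice, in the manner of Babson's criterion (see \cite[App.~B]{AD02}).

Fix $Y\in\cF_{j-1}(X)$ and let $G=\{(Y',Z')\in\cF_j(X)\mid Y'\leq Y\}$. We have to show that $G$ is contractible. It contains the fibre $f^{-1}(Y)=\cK(X,Y)$, which is contractible by Lemma~\ref{lem:step}. So it is enough to show that the inclusion $f^{-1}(Y)\to G$ is an equivalence. This holds if
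\[
 \cK'=\{Z\in\cK(X,Y)\mid Z\geq Z'\}
\]
is contractible for every $(Y',Z')\in G$.

Note that $Z'\geq X_j$. Let $X'$ be the tuple that results from $X$ by replacing $X_j$ with $Z'$. Choose $z,z'\in O(X)$ with $s_{\theta_i}(z)=Y_i$ and $s_{\theta_i}(z')=Y'_i$ for $i<j$, and with $s_{\theta_j}(z')=Z'$. For small $\varepsilon>0$, the point $z'+\varepsilon z$ lies in $O(X')$ and satisfies
\[
 s_{\theta_i}(z'+\varepsilon z)=Y'_i\circ Y_i=Y_i\qquad\text{for }i<j.
\]
Hence $X'\in\cR_\Theta$ and $Y\in\cF_{j-1}(X')$. Since $\cK'=\cK(X',Y)$, Lemma~\ref{lem:step} shows that $\cK'$ is contractible.
\end{proof}

\begin{cor}\label{cor:angles}
Let $\Theta\subset\Psi$ be finite subsets of $[0,\pi)$ with $\#\Theta\geq2$. Then the inclusion $U_\Theta\subset U_\Psi$ is an equivalence.
\end{cor}

\begin{proof}
Let $\iota:\cR_\Theta\setminus0\to\cR_\Psi\setminus0$ be the extension by zero covectors. A non-zero admissible vector has at most one zero entry, so restriction to $\Theta$ defines an order preserving map $r_\Theta:\cF_\Psi\setminus0\to\cR_\Theta\setminus0$. The preimage of the upper set of $X$ is $\{Y\in\cF_\Psi\mid Y\geq\iota(X)\}$, which is contractible by Proposition~\ref{prop:complete}. Thus $r_\Theta$ is an equivalence.

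The same argument applies to $r_\Psi$, and $\iota\circ r_\Theta\leq r_\Psi$. Therefore $\iota$ is an equivalence. Finally, $\iota\circ\rho_\Theta\leq\rho_\Psi$ on $U_\Theta$, and the claim follows from Lemma~\ref{lem:rho}.
\end{proof}

\subsection{The homotopy type}
We call a map between spaces with involution a \emph{$\Z/2$-equivalence} if it is equivariant, is an equivalence, and restricts to an equivalence of the fixed point sets.

\begin{thm}\label{thm:projective}
For every basis $B$ of $M$, the coordinate projection $\Pi(M)\to\bP(\C^B)$ is a $\Z/2$-equivalence with respect to complex conjugation.
\end{thm}

\begin{proof}
Let $\Theta=\{0,\pi/2\}$. Then $\cR_\Theta=\cV^*(M)^2$, since every pair of signs is admissible. Consider the maps
\[
 \alpha:\ \cR_\Theta\setminus0\longrightarrow(\bbS^B)^2\setminus0\qquad\text{and}\qquad\beta:\ \C^B\setminus0\longrightarrow(\bbS^B)^2\setminus0,
\]
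where $\alpha$ restricts both covectors to $B$ and $\beta(z)=(\sign\Re z,\sign\Im z)$. The preimage under $\beta$ of a principal upper set is open, convex and non-empty. Its preimage under $\alpha$ is a product of two sets as in Lemma~\ref{lem:convex}, and these are non-empty because $B$ is a basis. So $\alpha$ and $\beta$ are equivalences.

We have $\alpha(\rho_\Theta(z))\leq\beta(z|_B)$ for all $z\in U_\Theta$. By Lemma~\ref{lem:rho}, the projection $U_\Theta\to\C^B\setminus0$ is an equivalence. By Corollary~\ref{cor:angles}, the same holds for every $U_\Psi$ with $\Psi\supset\Theta$. Every compact subset of $U(M)$ lies in one of these open sets, so $U(M)\to\C^B\setminus0$ is an equivalence. It is a map of principal $\C^\times$-bundles, and hence $\Pi(M)\to\bP(\C^B)$ is an equivalence.

The fixed point set of $\Pi(M)$ is $U_\R/\R^\times$, where
\[
 U_\R=U(M)\cap\R^E=\{x\in\R^E\mid\lfloor\sign x\rfloor\neq0\}.
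\]
As in Lemma~\ref{lem:rho}, the map $x\mapsto\lfloor\sign x\rfloor$ is an equivalence $U_\R\to\cV^*(M)\setminus0$. The above argument, with one covector in place of two, shows that $U_\R\to\R^B\setminus0$ is an equivalence. Passing to the quotients by $\R^\times$ completes the proof.
\end{proof}

\section{Characteristic classes}

\subsection{Projective bundles of vector bundles}\label{sec:classical}
We treat two multiplicative cohomology theories $h$ on spaces with involution at the same time. The first is $H^*(-;\Z)$, which ignores the involution. The second is the representable version of Atiyah's theory $KR^*$ from \cite{Ati66}, which equals $KO^*$ on spaces with trivial involution. Both are evaluated on equivariant CW approximations. Thus they invert $\Z/2$-equivalences, have Mayer--Vietoris sequences for invariant open sets, and have Milnor sequences for increasing unions of such sets.

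Let $V$ be a real vector bundle of rank $k$ on a CW complex $A$ with trivial involution. Conjugation acts on $\bP(V\otimes\C)$ and on its tautological line bundle $L$. We put $t=c_1(L^\vee)$ for $h=H^*$ and $t=[L]$ for $h=KR^*$, and we use this notation for every tautological line bundle below.

The \emph{projective bundle theorem} states that $h^*(\bP(V\otimes\C))$ is a free $h^*(A)$-module with basis $1,t,\dots,t^{k-1}$. For $KR^*$ and $A$ a point, it follows from Atiyah's periodicity theorem \cite[\S2]{Ati66} and the filtration of $\bP(\C^k)$ by coordinate subspaces, whose quotients are the one-point compactifications of the spaces $\C^j$. The general case follows by the Leray--Hirsch argument.

Consequently, there is a unique monic polynomial $f_V$ of degree $k$ over $h^*(A)$ with $f_V(t)=0$. Since $L$ is a subbundle of the pullback of $V\otimes\C$, this polynomial is
\begin{equation}\label{eq:classical}
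 f_V(T)=\sum_{i=0}^k c_i(V\otimes\C)\,T^{k-i}\qquad\text{or}\qquad f_V(T)=\sum_{i=0}^k(-1)^i[\Lambda^iV]\,T^{k-i},
\end{equation}
respectively. Grothendieck \cite{Gro58} uses such a relation to define Chern classes, and we follow his method.

\subsection{Projective bundles of matroid bundles}
Let $\xi:Q\to\MacP(k,E)$ be a matroid bundle. We let the involution act trivially on $|Q|$.

\begin{df}
The \emph{complex projective bundle of $\xi$} is the invariant open subset
\[
 \Pi(\xi)=\bigcup_{q\in Q}\ \St(q)\times\Pi(\xi_q)
\]
of $|Q|\times\bP(\C^E)$. We equip it with the projection to $|Q|$ and with the pullback $L$ of the tautological line bundle on $\bP(\C^E)$.
\end{df}

\begin{thm}\label{thm:LH}
The $h^*(|Q|)$-module $h^*(\Pi(\xi))$ is free with basis $1,t,\dots,t^{k-1}$.
\end{thm}

\begin{proof}
For a non-empty finite chain $\sigma$ in $Q$, put $\Pi_\sigma=\St(\sigma)\times\Pi(\xi_{\max\sigma})$. If $\sigma\cup\tau$ is a chain, then $\St(\sigma)\cap\St(\tau)=\St(\sigma\cup\tau)$, and the monotonicity in Lemma~\ref{lem:U} gives $\Pi_\sigma\cap\Pi_\tau=\Pi_{\sigma\cup\tau}$. Otherwise both intersections are empty.

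We show by induction on $r$ that for all chains $\sigma_1,\dots,\sigma_r$, the map
\[
 \bigoplus_{j=0}^{k-1}h^*\Big(\bigcup_{i=1}^r\St(\sigma_i)\Big)\longrightarrow h^*\Big(\bigcup_{i=1}^r\Pi_{\sigma_i}\Big),\qquad(a_j)\longmapsto\sum_j a_jt^j,
\]
is bijective. For $r=1$, choose a basis $B$ of $\xi_{\max\sigma_1}$. The open star is contractible, so the coordinate projection $\Pi_{\sigma_1}\to\bP(\C^B)$ is a $\Z/2$-equivalence by Theorem~\ref{thm:projective}. It maps each line isomorphically onto its image and thus preserves $t$. The claim now follows from the projective bundle theorem over a point.

For $r>1$, the intersection of the last set with the union of the others is a union of at most $r-1$ sets of the same kind, and it is indexed by the same chains on both sides. The Mayer--Vietoris sequences and the five lemma complete the induction.

If $Q$ is finite, we apply this to the chains with one element. If $Q$ is infinite, we exhaust it by finite subsets and compare the Milnor sequences.
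\end{proof}

\begin{df}
Let $f_\xi(T)=T^k+b_1T^{k-1}+\dots+b_k$ be the unique monic polynomial of degree $k$ over $h^*(|Q|)$ with $f_\xi(t)=0$. For $h=H^*$ we put
\[
 c_i(\xi)=b_i\in H^{2i}(|Q|;\Z)\qquad\text{and}\qquad p_i(\xi)=(-1)^ic_{2i}(\xi),
\]
where $b_0=1$ and $b_i=0$ for $i>k$. For $h=KR^*$ we put $[\xi]=-b_1\in KO(|Q|)$.
\end{df}

An order preserving map $g:Q'\to Q$ induces a map $\Pi(\xi\circ g)\to\Pi(\xi)$ over $|g|$ that preserves $t$. By uniqueness, $f_{\xi\circ g}=|g|^*f_\xi$. In the same way, $f_\xi$ does not change if we add loops to $E$. Hence all these classes are pulled back from $|\MacP(k,\infty)|$, and they depend only on the isomorphism class of $\xi$.

\subsection{Direct sums}
Let $\xi$ and $\eta$ be matroid bundles over $Q$ with disjoint ground sets $E$ and $F$. Their direct sum is given by $(\xi\oplus\eta)_q=\xi_q\oplus\eta_q$.

\begin{prop}\label{prop:sum}
We have $f_{\xi\oplus\eta}=f_\xi f_\eta$.
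\end{prop}

\begin{proof}
The cocircuits of a direct sum are those of the summands, extended by zero. Thus
\[
 U(\xi_q\oplus\eta_q)=\big(U(\xi_q)\times\C^F\big)\cup\big(\C^E\times U(\eta_q)\big).
\]
Accordingly, $\Pi(\xi\oplus\eta)$ is the union of two invariant open sets. The coordinate projections map them to $\Pi(\xi)$ and to $\Pi(\eta)$, compatibly with $t$ and with the maps to $|Q|$. So $f_\xi(t)$ vanishes on the first set and $f_\eta(t)$ on the second. Lifting both classes to relative cohomology shows that their product vanishes on the union. Since $f_\xi f_\eta$ is monic of the right degree, it equals $f_{\xi\oplus\eta}$.
\end{proof}

\subsection{Comparison with vector bundles}
Here we use that $\Pi(M)$ contains all phased flags.

\begin{prop}\label{prop:comparison}
Let $A$ be a CW complex and $V$ the vector bundle given by a continuous map $a\mapsto V_a$ from $A$ to $\Gr(k,\R^E)$. Let $\xi:Q\to\MacP(k,E)$ be a matroid bundle and $g:A\to|Q|$ a continuous map. Assume that for every $a\in A$, there is a $q\in Q$ with $g(a)\in\St(q)$ and $\xi_q\leq\mu(V_a)$. Then $g^*p_i(\xi)=p_i(V)$ and $g^*[\xi]=[V]$.

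By \eqref{eq:mu}, this applies to the maps $\tmu$ and the tautological bundles.
\end{prop}

\begin{proof}
Let $z\in V_a\otimes\C$ be non-zero and choose $q$ as in the hypothesis. By Proposition~\ref{prop:flags} and Lemma~\ref{lem:U}, we have $z\in U(\mu(V_a))\subset U(\xi_q)$. Therefore $(a,[z])\mapsto(g(a),[z])$ is a continuous equivariant map $\bP(V\otimes\C)\to\Pi(\xi)$ over $g$, and it preserves $t$. It follows that the monic polynomial $g^*f_\xi$ vanishes at $t$, so $g^*f_\xi=f_V$. Now compare coefficients with \eqref{eq:classical} and use $p_i(V)=(-1)^ic_{2i}(V\otimes\C)$.
\end{proof}

\begin{thm}\label{thm:classes}
The classes $p_i(\xi)$ and $[\xi]$ have the properties \textup{(1)--(3)} of Theorem~\ref{thmB}.
\end{thm}

\begin{proof}
Over a vertex $q$ of $|Q|$, Theorem~\ref{thm:projective} identifies $f_\xi$ with the polynomial of the trivial bundle of rank $k$. So $[\xi]$ has rank $k$. The vanishing of $p_i(\xi)$ for $2i>k$ holds by definition.

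Proposition~\ref{prop:sum} shows that $[\xi]$ is additive and that the total class $\sum c_i(\xi)$ is multiplicative. In integral cohomology, conjugation fixes $H^*(|Q|;\Z)$ and sends $t$ to $-t$. Hence $f_\xi(T)=(-1)^kf_\xi(-T)$, which means that $2c_i(\xi)=0$ for odd $i$. This gives the product formula for Pontryagin classes modulo $2$-torsion.

Property (3) is Proposition~\ref{prop:comparison} for $g=\tmu$.
\end{proof}

\begin{cor}\label{cor:kappa}
There is a map $\kappa:|\MacP(k,\infty)|\to BO$ such that $\kappa\circ\tmu$ is homotopic to the stabilization map $BO(k)\to BO$.
\end{cor}

\begin{proof}
Let $\kappa$ represent the class $[\xi]-k$ of rank $0$, where $\xi$ is the universal matroid bundle. Then $\kappa\circ\tmu$ represents $[\gamma]-k$, and so does the stabilization map.
\end{proof}

\subsection{MacPherson's conjecture}
For the last step, we cite the stable splitting of $BO(n)$ by Mitchell and Priddy \cite{MP89}, which refines a theorem of Snaith \cite{Sna79}: for every $n\geq1$, the map $\Sigma^\infty BO(n-1)_+\to\Sigma^\infty BO(n)_+$ has a left inverse in the stable homotopy category.

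\begin{thm}\label{thm:conjecture}
The map $\Sigma^\infty\tmu_+:\Sigma^\infty BO(k)_+\to\Sigma^\infty|\MacP(k,\infty)|_+$ has a left inverse in the stable homotopy category. In particular, $\tmu^*$ is split surjective in every generalized cohomology theory.
\end{thm}

\begin{proof}
Composing the above left inverses gives maps $\Sigma^\infty BO(n)_+\to\Sigma^\infty BO(k)_+$ for $n\geq k$ that are compatible up to homotopy. Since $BO$ is the homotopy colimit of the spaces $BO(n)$, they extend to a map $r:\Sigma^\infty BO_+\to\Sigma^\infty BO(k)_+$ that is left inverse to stabilization. By Corollary~\ref{cor:kappa}, the composite $r\circ\Sigma^\infty\kappa_+$ is left inverse to $\Sigma^\infty\tmu_+$.
\end{proof}

\begin{rem}
Surjectivity in integral cohomology needs neither $KR$-theory nor the stable splitting. By \cite{Bro82}, the ring $H^*(BO(k);\Z)$ is generated by the Pontryagin classes and by Bocksteins of classes modulo $2$. The former lie in the image of $\tmu^*$ by the case $h=H^*$ of Proposition~\ref{prop:comparison}, and the latter by \cite[Thm.~A]{AD02}.
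\end{rem}

\end{document}
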